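\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\PV}{P.\!V.\!}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\numberwithin{equation}{section}

\title[The nonlocal Bernstein theorem fails in dimension seven]{Fields of extremals around nonlocal Lawson cones and the failure of the Bernstein theorem in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every small enough $s>0$, there is a smooth non-affine function on $\R^7$ whose graph has zero nonlocal mean curvature of order $s$. In this dimension entire minimal graphs are hyperplanes, both for the classical perimeter and for $s$ close to $1$. The critical dimension in the nonlocal Bernstein problem therefore depends on $s$.

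The result comes from a general principle. If a Lawson cone minimizes the fractional perimeter and its two indicial roots differ by less than $2$, then it is embedded in a field of extremals, and its cylinder is the blow-down of an entire graph. Neither strict stability nor strict minimality is assumed. For small $s$ we verify the condition on the roots for all Lawson cones in $\R^7$, one of which was recently shown by Palatucci to be a minimizer.
\end{abstract}

\maketitle

\section{Introduction}

The Bernstein problem asks whether an entire solution of the minimal surface equation in $\R^n$ must be affine. The answer is yes for $n\le7$, by Simons~\cite{Simons}, and no for $n\ge8$, by Bombieri, De Giorgi, and Giusti~\cite{BDG}. Fields of extremals, that is, foliations by critical points, are behind the negative answer: one such field calibrates the Simons cone, and the graph is built around it.

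The theory of fields of extremals was extended to nonlocal perimeters by Cabr\'e~\cite{Cabre} (see also Pagliari~\cite{Pagliari}), and to general nonlocal functionals by Cabr\'e, Erneta, and Felipe-Navarro~\cite{CEF}. Those works deduce minimality from a field. Here we go in the opposite direction. Starting from the minimality of a cone, we produce a field, and we use its leaves as barriers. This leads to a counterexample to the nonlocal Bernstein theorem in a dimension where the classical theorem is true.

\subsection{The nonlocal Bernstein problem}

Given $s\in(0,1)$, let $K(X)=|X|^{-N-s}$ in $\R^N$, where $N$ will be $n$ or $n+1$. The fractional perimeter of $E\subset\R^N$ in $\Omega$, introduced by Caffarelli, Roquejoffre, and Savin~\cite{CRS}, is
\[
P_s(E;\Omega)=\frac12\iint_{\R^{2N}\setminus(\Omega^c\times\Omega^c)}|\one_E(X)-\one_E(Y)|\,K(X-Y)\d X\d Y .
\]
We call $E$ a \emph{minimizer} if it minimizes $P_s$ in every ball among sets that agree with it outside the ball. The Euler-Lagrange operator is the nonlocal mean curvature
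\[
H_E(X)=\PV\int_{\R^N}(\one_{E^c}-\one_E)(Y)\,K(X-Y)\d Y .
\]
An \emph{entire $s$-minimal graph over $\R^n$} is a smooth function $u\colon\R^n\to\R$ whose subgraph $E=\{(x,h)\colon h<u(x)\}$ satisfies $H_E=0$ on $\partial E$. The vertical translates of $E$ form a field of extremals, so $E$ is a minimizer by~\cite{Cabre}.

Figalli and Valdinoci~\cite{FV} proved that such a function is affine whenever there are no singular minimizing cones in $\R^n$. This is the case for $n\le2$ and all $s$~\cite{SV}, for $n=3$ and small $s$~\cite{Tsiamis}, and for $n\le7$ and $s$ close to $1$~\cite{CV}; see also~\cite{DSTV} for stable cones.

Counterexamples are very recent. Novaga and Paolini~\cite{NP} showed that the Simons cone in $\R^8$ is a minimizer for $s$ close to $1$. Del Pino and Wei constructed non-affine entire $s$-minimal graphs over $\R^8$, first for $s$ close to $1$~\cite{dPW1} and then, together with the minimality of the Simons cone, for every $s$~\cite{dPW2}. To our knowledge no example was known over $\R^n$ with $n\le 7$.

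\subsection{Lawson cones}

Write $n=m+k$ with $m,k\ge1$, and $x=(x',x'')\in\R^m\times\R^k$. D\'avila, del Pino, and Wei~\cite[Theorem~3]{DdPW} proved that there is exactly one pair $a,b>0$, with $a^2+b^2=1$, for which the \emph{nonlocal Lawson cone}
\[
\C=\{x\in\R^n\colon b|x'|>a|x''|\}
\]
has zero nonlocal mean curvature away from the origin. They also found that these cones are stable in $\R^7$ when $s$ is small; see~\cite{GQWZ} for further results on their stability. Minimality was established in the following preprint.

\begin{theorem}[Palatucci~\cite{Pal}]\label{thm:pal}
There are $m,k$ with $m+k=7$ such that $\C$ is a minimizer for all sufficiently small $s$.
\end{theorem}

The Jacobi operator of a smooth boundary $\partial F\subset\R^n$, with outer normal $\nu$, is
\[
J\phi(x)=\PV\int_{\partial F}\big(\phi(y)-\nu(x)\cdot\nu(y)\,\phi(x)\big)K(x-y)\d\mathcal H^{n-1}(y).
\]
Let $M=\partial\C\cap S^{n-1}$ and $r=|x|$. On $\partial\C$, scaling and symmetry give
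\begin{equation}\label{defLambda}
J(r^{-\gamma})=|M|\,\Lambda(\gamma)\,r^{-\gamma-1-s}\qquad\text{for }-1-s<\operatorname{Re}\gamma<n-1,
\end{equation}
and this defines the function $\Lambda$. Let $\gamma_*=(n-2-s)/2$. We will see that, if $\C$ is a minimizer, the zeros of $\Lambda$ are two real numbers $\gamma_\pm=\gamma_*\pm\alpha$, with $\alpha\ge0$. The \emph{gap condition} is
\begin{equation}\label{gap}
\Lambda(\gamma_*-1)>0 .
\end{equation}
For a minimizing cone it is equivalent to $\gamma_+-\gamma_-<2$.

\subsection{Main results}

Our main result is the following.

\begin{theorem}\label{thm:main}
There exists $s_0\in(0,1)$ such that, for every $s\in(0,s_0)$, there is an entire $s$-minimal graph over $\R^7$ which is not affine.
\end{theorem}

Thus the Bernstein theorem over $\R^7$ is true for $s$ close to $1$ and false for $s$ close to $0$. Theorem~\ref{thm:main} follows from Theorem~\ref{thm:pal} and the next two statements, whose proofs do not use~\cite{Pal}.

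\begin{theorem}\label{thm:general}
Let $n=m+k\ge7$ and $s\in(0,1)$. Assume that $\C$ is a minimizer and satisfies~\eqref{gap}.

Then:
\begin{enumerate}[label={\rm(\alph*)}]
\item There are minimizers $F_-\subset\C\subset F_+$ with smooth boundaries such that $\partial\C$ and the dilations of $\partial F_\pm$ foliate $\R^n$.
\item There is a non-affine entire $s$-minimal graph $u$ over $\R^n$, which is a nondecreasing function of $|x'|$ and a nonincreasing function of $|x''|$. The blow-downs of its subgraph converge to $\C\times\R$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:gap}
If $s$ is small enough, every nonlocal Lawson cone in $\R^7$ satisfies~\eqref{gap}.
\end{proposition}

We do not know whether $7$ is the lowest dimension for a counterexample, and we do not determine the growth rate of $u$.

\subsection{A Liouville theorem for monotone minimizers}

We work in the following classes. For $E\subset\R^{n+1}$ we write $E_h=\{x\colon(x,h)\in E\}$.

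\begin{definition}
A set $F\subset\R^n$ is \emph{admissible} if $x\in F$, $|\bar x'|\ge|x'|$, and $|\bar x''|\le|x''|$ imply $\bar x\in F$. A set $E\subset\R^{n+1}$ is \emph{admissible} if the slices $E_h$ are admissible and nonincreasing in $h$. We denote by $\M_n$ and $\M_{n+1}$ the admissible minimizers in $\R^n$ and $\R^{n+1}$, and we set $Z=\C\times\R$.
\end{definition}

A blow-up argument, in the spirit of Jerison and Monneau~\cite{JM}, gives a nontrivial element of $\M_{n+1}$. However, such a set is the subgraph of a function that could take the values $\pm\infty$. The heart of the paper is to rule this out.

\begin{theorem}\label{thm:liouville}
Under the assumptions of Theorem~\ref{thm:general}, let $E\in\M_{n+1}$ neither contain $Z$ nor be contained in $Z$.

Then, $E$ is the subgraph of a smooth function $u\colon\R^n\to\R$.
\end{theorem}

In the local setting, the foliation associated with a minimizing cone is due to Hardt and Simon~\cite{HS}. Simon~\cite{Simon} constructed entire graphs from certain strictly minimizing cones. Edelen and Sz\'ekelyhidi~\cite{ES} proved a Liouville theorem on one side of a cylindrical cone, under strict stability and strict minimality. We borrow from these works the idea of building barriers from leaves whose parameter varies slowly along the axis.

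We do not assume that the cone is strictly minimizing, so the leaves may decay at either of the rates $r^{-\gamma_\pm}$. Condition~\eqref{gap} lets us treat both rates with a single barrier. That barrier takes advantage of nonlocality: its $x$-dependent part is constant near the axis, but is nevertheless a strict subsolution there.

\subsection{Outline of the article}

Section~\ref{sec:known} lists the known results that we use. Section~\ref{sec:jacobi} inverts the Jacobi operator of the cone on radial functions. In Section~\ref{sec:leaves} we show that every nontrivial element of $\M_n$ other than $\C$ is a leaf of a field. Section~\ref{sec:liouville} contains the barrier and the proof of Theorem~\ref{thm:liouville}. Theorems~\ref{thm:general} and~\ref{thm:main} are proved in Section~\ref{sec:construction}, and Proposition~\ref{prop:gap} in Appendix~\ref{sec:gap}.

\section{Known results and admissible cones}\label{sec:known}

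We identify a minimizer with its measure-theoretic interior. We will use the following facts.

\begin{enumerate}[label={\rm(K\arabic*)},leftmargin=*]
\item\label{K1} Minimizers are compact in $L^1_{\rm loc}$, and their boundaries then converge locally in the Hausdorff distance~\cite{CRS}. With the same proof, the $L^1_{\rm loc}$ compactness holds for minimizers of $P_s(E)-\int_Ef_j$, when the $f_j$ are locally uniformly bounded and converge a.e.
\item\label{K2} Blow-ups at a boundary point, and blow-downs, subconverge to nontrivial minimizing cones. By the monotonicity formula, a minimizer with the same cone as a blow-up at $0$ and as a blow-down is that cone. If a blow-down is a half-space, so is the minimizer~\cite{CRS}.
\item\label{K3} A minimizer is smooth near every point with a flat blow-up. Convergence of minimizers is smooth near the regular points of the limit~\cite{CRS,BFV,FV}.
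\item\label{K4} Let $E$ be a minimizer and $X_0\in\partial E\cap\partial D$. If, near $X_0$, the set $D$ is smooth and contained in $E$, then~\cite[Theorem~5.1]{CRS}
\[
H_D(X_0)\ge2\int(\one_E-\one_D)(Y)K(X_0-Y)\d Y .
\]
\item\label{K5} $F\times\R$ is a minimizer if and only if $F$ is~\cite{CRS}. Nontrivial minimizing cones in $\R^2$ are half-planes~\cite{SV}.
\item\label{K6} Two nested minimizers whose boundaries have a common point coincide~\cite{DSV}.
\item\label{K7} If the subgraph of a locally bounded function on $\R^n$ is a minimizer, the function is smooth~\cite[Theorem~1.1]{CC}.
\item\label{K8} On the regular part of a minimizer, $\int\phi\,J\phi\le0$ for all Lipschitz $\phi$ with compact support~\cite{DdPW,FFMMM}.
\end{enumerate}

The classes $\M_n$ and $\M_{n+1}$ are closed under dilations and limits, and $\M_{n+1}$ also under vertical translations. Given $E\in\M_{n+1}$, the monotone limits
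\[
E^{\pm}=\lim_{h\to\pm\infty}E_h
\]
belong to $\M_n$, by~\ref{K1} and~\ref{K5}, and $E^+\times\R\subset E\subset E^-\times\R$. If $E^+=\emptyset$ and $E^-=\R^n$, then~\ref{K1} shows that $E$ is the subgraph of a locally bounded function. This function is smooth by~\ref{K7}.

\begin{lemma}\label{lem:cones}
The only possible nontrivial cone in $\M_n$ is $\C$. The only possible nontrivial cones in $\M_{n+1}$ are $Z$ and $\{h<0\}$.
\end{lemma}

\begin{proof}
A nontrivial admissible cone in $\R^n$ has the form $\{b|x'|>a|x''|\}$, and its aperture is determined by the equation. Let $E\in\M_{n+1}$ be a nontrivial cone. Then $E^\pm$ are cones in $\M_n$. If one of them is $\C$, then $E=Z$ by~\ref{K6}. Otherwise $E$ is the subgraph of a smooth, even, $1$-homogeneous function, which must vanish.
\end{proof}

In Sections~\ref{sec:jacobi} to~\ref{sec:construction} the assumptions of Theorem~\ref{thm:general} are in force. Constants may depend on $n$, $s$, and the sets under consideration.

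\section{The Jacobi operator of a Lawson cone}\label{sec:jacobi}

Fix $e\in M$. For $y\in M$ let $\xi=e\cdot y$, and denote by $\langle\,\cdot\,\rangle$ the average over $y\in M$. Set $\sigma=(n+s)/2$ and
\[
\K_\gamma(\xi)=\int_0^\infty\frac{r^{n-2-\gamma}\d r}{(1+r^2-2r\xi)^{\sigma}}
=\int_\R\frac{e^{-(\gamma-\gamma_*)t}\d t}{(2\cosh t-2\xi)^{\sigma}} .
\]
Then $\Lambda(\gamma)=\langle\K_\gamma-\nu(e)\cdot\nu(y)\,\K_0\rangle$. By the divergence theorem, every smooth boundary satisfies
\begin{equation}\label{bdryH}
H_F(x)=\frac2s\int_{\partial F}(y-x)\cdot\nu(y)\,K(x-y)\d\mathcal H^{n-1}(y).
\end{equation}
Hence $H_\C(e)=0$ means that $\langle e\cdot\nu(y)\,\K_0\rangle=0$. If $y=(a\omega',b\omega'')$, then $\nu(y)=(-b\omega',a\omega'')$. Thus $\nu(e)\cdot\nu(y)-\xi$ is a constant multiple of $e\cdot\nu(y)$, and
\begin{equation}\label{Lambda}
\Lambda(\gamma)=\langle\K_\gamma(\xi)-\xi\,\K_0(\xi)\rangle .
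\end{equation}

Let $\mathsf k(t)=\langle(2\cosh t-2\xi)^{-\sigma}\rangle$, which is comparable to $|t|^{-2-s}$ near $t=0$. For $\phi=r^{-\gamma_*}f(\log r)$ we have $J\phi=|M|\,r^{-\gamma_*-1-s}(\mathcal Af)(\log r)$, where
\begin{equation}\label{opA}
\mathcal Af(t)=\Lambda(\gamma_*)f(t)+\PV\int_\R\big(f(t+\tau)-f(t)\big)\,\mathsf k(\tau)\d\tau .
\end{equation}
Using~\ref{K8} with $f$ a slowly varying cutoff, we get $\Lambda(\gamma_*)\le0$.

The next lemma shows that $\Lambda$ has no complex zeros, which will prevent minimizers from oscillating around the cone.

\begin{lemma}\label{lem:pick}
There are $\alpha\in[0,1)$, $c_0>0$, and an even function $\mathcal G_1\ge0$ such that, for $|\operatorname{Re}z|<\sigma$, the integral below converges and
\[
\frac1{\Lambda(\gamma_*+z)}=\frac{c_0}{z^2-\alpha^2}-\int_\R\mathcal G_1(t)\,e^{-zt}\d t .
\]
Moreover, $\Lambda(\beta)>0$ for $0\le\beta<\gamma_*-\alpha$.
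\end{lemma}

\begin{proof}
The generating function of the Gegenbauer polynomials $C_l^\sigma$ gives
\[
\mathsf k(t)=\sum_{l\ge0}\mathsf c_l\,e^{-(\sigma+l)|t|},\qquad \mathsf c_l=\langle C_l^\sigma(\xi)\rangle .
\]
Since $\sigma\ge(n-2)/2$, the kernel $C_l^\sigma(x\cdot y)$ is positive definite on $S^{n-1}$~\cite{Schoenberg}. Since $M$ is homogeneous, $\mathsf c_l$ is the average of this kernel over $M\times M$. Therefore $\mathsf c_l\ge0$, and $\mathsf c_0=1$. By~\eqref{opA}, $\Lambda(\gamma_*+z)=\mathsf f(z^2)$, where
\[
\mathsf f(\zeta)=\Lambda(\gamma_*)+\sum_{l\ge0}\mathsf c_l\Big(\frac{2(\sigma+l)}{(\sigma+l)^2-\zeta}-\frac2{\sigma+l}\Big).
\]
The function $\mathsf f$ is holomorphic off $[\sigma^2,\infty)$ and maps the upper half-plane into itself. On $(-\infty,\sigma^2)$ it increases from $-\infty$ (because $\int\mathsf k=\infty$) to $+\infty$. It thus has exactly one zero $\alpha^2$, which is simple. We have $\alpha^2\ge0$ because $\Lambda(\gamma_*)\le0$, and $\alpha<1$ by~\eqref{gap}. The last assertion of the lemma follows.

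The function $-1/\mathsf f$ also preserves the upper half-plane, and it tends to $0$ at $-\infty$. Its Nevanlinna representation~\cite[Chapter~II]{Donoghue} therefore reads
\[
-\frac1{\mathsf f(\zeta)}=\frac{c_0}{\alpha^2-\zeta}+\int_{[\sigma,\infty)}\frac{\d\mu(\tau)}{\tau^2-\zeta}
\]
for a nonnegative measure $\mu$. Take $\mathcal G_1(t)=\int(2\tau)^{-1}e^{-\tau|t|}\d\mu(\tau)$.
\end{proof}

Set $\gamma_\pm=\gamma_*\pm\alpha$. Since $n\ge7$ and $\alpha<1$, we have
\begin{equation}\label{roots}
\gamma_->1,\qquad 1+\gamma_+<2(1+\gamma_-),\qquad 1+\gamma_+<n-1 .
\end{equation}

\section{The field of extremals}\label{sec:leaves}

We write $\varrho(y)=(1+|y|^2)^{1/2}$, and $A\asymp B$ when $A/B$ lies between two positive constants. Throughout this section, $F\in\M_n$ is different from $\emptyset$, $\C$, and $\R^n$.

\begin{lemma}\label{lem:expansion}
The boundary $\partial F$ is smooth and does not contain the origin. Outside a compact set it is the normal graph over $\partial\C$ of a function $p(r)$. For some $\epsilon>0$ and $a_\pm\in\R$,
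\begin{equation}\label{expansion}
p(r)=a_-r^{-\gamma_-}+a_+r^{-\gamma_+}+O(r^{-\gamma_+-\epsilon}),
\end{equation}
where the first term is $a_-r^{-\gamma_*}\log r$ if $\alpha=0$. The expansion can be differentiated three times.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cones}, the blow-downs of $F$ converge to $\C$. If $0\in\partial F$, so do the blow-ups, and $F=\C$ by~\ref{K2}. Hence $0\notin\partial F$.

At a boundary point with $x'\ne0$ and $x''\ne0$, a blow-up depends on two variables and is flat by~\ref{K5}. If $x'=0$ or $x''=0$, admissibility forces a blow-up, or its complement, to be a convex cone. Its nonlocal mean curvature vanishes, so it is a half-space. By~\ref{K3}, $\partial F$ is smooth, and far away it is a normal graph with $r^{j-1}p^{(j)}(r)\to0$ for every $j\ge0$.

Cut off $p$ so that it vanishes for small $r$, and set
\[
\varepsilon(t)=e^{-t}p(e^t),\qquad g(t)=|M|^{-1}e^{st}(Jp)(e^t).
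\]
Both functions are bounded, $\varepsilon$ vanishes near $-\infty$, and $g=O(e^{st})$ there. By~\eqref{opA}, $\mathcal A(e^{(\gamma_*+1)t}\varepsilon)=e^{(\gamma_*+1)t}g$. We take the two-sided Laplace transform in the strip $\gamma_*+1<\operatorname{Re}z<\sigma$, which has width $s$. Lemma~\ref{lem:pick} gives
\begin{equation}\label{green}
\varepsilon=\mathcal G*g,\qquad \mathcal G(t)=e^{-(\gamma_*+1)t}\Big(c_0\frac{\sinh\alpha t}{\alpha}\one_{\{t>0\}}-\mathcal G_1(t)\Big).
\end{equation}
Here $\int|\mathcal G(t)|e^{\theta t}\d t<\infty$ for $0\le\theta<1+\gamma_-$. For the part containing $\mathcal G_1$, this holds for $0\le\theta<n$.

Next we expand the equation $H_F=0$ in powers of $p$, using~\eqref{bdryH}. The integrand and its derivatives with respect to $p\in C^2$ are $O(|x-y|^{2-n-s})$ near the diagonal, and hence integrable. The zeroth order term vanishes and the first order term is $-2Jp$. Estimating the remainder on each dyadic annulus, and the compact part separately, we obtain
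\[
|g(t)|\le C\int_\R\min\{e^{-(n-1)(t-\tau)},e^{s(t-\tau)}\}\,\|\varepsilon\|^2_{C^2(\tau-1,\tau+1)}\d\tau+C\min\{1,e^{-(n-1)t}\}.
\]
By~\eqref{roots} we can choose $q\in(1,2)$ and $\theta<1+\gamma_-$ with $1+\gamma_+<q\theta<n-1$. All derivatives of $\varepsilon$ are bounded, so by interpolation the squared norm above is at most $C\sup_{(\tau-1,\tau+1)}|\varepsilon|^q$.

Let $N_T=\sup_t|\varepsilon(t)|\,e^{\theta\min\{t_+,T\}}$, which is finite. Since $|\varepsilon|^{q-1}\to0$ at $+\infty$, the last estimate and~\eqref{green} give $N_T\le C+N_T/2$, with $C$ independent of $T$. Thus $\varepsilon=O(e^{-\theta t})$, and then $g=O(e^{-q\theta t})$, as $t\to+\infty$.

We return to~\eqref{green}. The part with $\mathcal G_1$ is $O(e^{-q\theta t})$. In the other part we extend the integration to the whole line. This produces the two explicit terms in~\eqref{expansion} and an error $O(e^{-q\theta t})$. The derivatives of the remainder are bounded by interpolation, after decreasing $\epsilon$.
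\end{proof}

\begin{lemma}\label{lem:sub}
Let $0<\beta<\gamma_-$. Let $d>0$ be a smooth solution of $Jd=0$ on $\partial F$ with $d=o(\varrho^{-\beta})$ at infinity.

Then, there is a smooth function $\psi\ge1$ on $\partial F$ such that $d\psi$ is a multiple of $\varrho^{-\beta}$ outside a compact set and
\[
J(d\psi)(x)=\PV\int_{\partial F}\big(\psi(y)-\psi(x)\big)d(y)K(x-y)\d\mathcal H^{n-1}(y)\ge c\,\varrho(x)^{-\beta-1-s}.
\]
\end{lemma}

\begin{proof}
Let $f=\varrho^{-\beta}$. The rescalings of $\partial F$ converge smoothly to $\partial\C$ and $\Lambda(\beta)>0$. Hence $Jf\ge c\varrho^{-\beta-1-s}$ outside some ball. Multiply $f$ by a constant so that $f\le d/2$ in this ball.

Let $\Phi$ be smooth and convex, with $\Phi=1$ on $[0,1/2]$ and $\Phi(t)=t$ for $t\ge2$, and set $\psi=\Phi(f/d)$. By convexity, and since $\Phi$ is not affine on the range of $f/d$, we have $J(d\psi)>\Phi'(f/d)\,Jf\ge0$ at every point. Outside a compact set, $\Phi'(f/d)=1$.
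\end{proof}

Dilations produce the Jacobi field $\delta(y)=y\cdot\nu(y)$, which satisfies $J\delta=0$ on $\partial F$. At infinity, $\delta=(p-rp')/\sqrt{1+p'^2}$.

\begin{proposition}\label{prop:leaf}
The function $\delta$ does not vanish. There is a function $\omega$ on $[1,\infty)$, equal to $r^{-\gamma_-}$, $r^{-\gamma_+}$, or $r^{-\gamma_*}(1+\log r)$, such that
\[
|\delta|\asymp\omega(\varrho),\qquad|\nabla^j\delta|\le C\varrho^{-j}\omega(\varrho)\quad(j=1,2),\qquad |p|\asymp\omega\ \text{ at infinity}.
\]
If $\delta>0$, then $F\supset\overline{\C}$ and the dilations of $\partial F$ foliate $\R^n\setminus\overline{\C}$. If $\delta<0$, then $\overline F\subset\C$ and they foliate $\C$.
\end{proposition}

We call $F$ an \emph{outer leaf} in the first case and an \emph{inner leaf} in the second.

\begin{proof}
We first show that $\delta$ does not change sign, by an argument that goes back to~\cite{BCN}. Let $\eta$ be a standard cutoff of $B_R$ in $B_{2R}$. Testing~\ref{K8} with $\delta_\pm\eta$ and using $J\delta=0$, we get
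\[
\iint\delta_\pm(x)\delta_\mp(y)\eta(x)^2K(x-y)\le\frac12\iint\delta_\pm(x)\delta_\pm(y)\big(\eta(x)-\eta(y)\big)^2K(x-y).
\]
If $(a_-,a_+)\ne(0,0)$, one of the functions $\delta_\pm$ has compact support, and for it the right-hand side vanishes when $R$ is large. If $a_-=a_+=0$, the right-hand side is $O(R^{2\gamma_*-2\gamma_+-2\epsilon})$, which tends to $0$. In both cases $\delta$ has one sign. It is not identically zero, since $F$ is not a cone. Evaluating $J\delta=0$ at a zero of $\delta$ shows that there is none.

Suppose that $a_-=a_+=0$. Apply Lemma~\ref{lem:sub} with $d=|\delta|$ and $\beta>\gamma_--\epsilon$, and set $\phi=d\psi$. Then
\[
\int\eta\,d\,J\phi=\frac12\iint\big(\eta(x)-\eta(y)\big)\big(d(x)\phi(y)-\phi(x)d(y)\big)K(x-y)=O(R^{\gamma_--\beta-\epsilon}).
\]
This tends to $0$, although $d\,J\phi>0$. Thus $(a_-,a_+)\neq(0,0)$, and the estimates follow from Lemma~\ref{lem:expansion}.

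Finally, all rays from the origin cross $\partial F$ transversally and with the same orientation, so each crosses at most once. Since $F$ is asymptotic to $\C$, the rays that do cross are exactly those in $\R^n\setminus\overline\C$ if $\delta>0$, and those in $\C$ if $\delta<0$.
\end{proof}

Leaves can be obtained from the slices of a minimizer in $\R^{n+1}$.

\begin{lemma}\label{lem:outer}
Assume that there is $E\in\M_{n+1}$, not contained in $Z$, whose blow-downs converge to $Z$.

Then, there exists an outer leaf.
\end{lemma}

\begin{proof}
The set $E^-$ is not contained in $\C$, so it is either an outer leaf or $\R^n$. In the second case, let $\tau(h)=\operatorname{dist}(0,\R^n\setminus E_h)$. As $h\to-\infty$, this function increases to infinity and is $o(|h|)$.

For each $j$ there is $h_j<-j$ with $\tau(h_j-j\tau(h_j))\le2\tau(h_j)$. Otherwise, iterating the map $h\mapsto h-j\tau(h)$ would give heights tending to $-\infty$ along which $|h|\le C+j\tau(h)$. A subsequence of $\tau(h_j)^{-1}(E-(0,h_j))$ converges to some $\widetilde E\in\M_{n+1}$. For every $h<0$, the slice $\widetilde E_h$ contains $B_1$ but not $\overline{B_2}$. Hence $\widetilde E^-$ is nontrivial and contains the origin, so it is an outer leaf.
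\end{proof}

\section{Minimizers that cross the cylinder are entire graphs}\label{sec:liouville}

\subsection{A barrier built from the field}

Let $F$ be an inner or outer leaf, and let $\gamma\in\{\gamma_-,\gamma_+\}$ be the exponent in $\omega$. Fix $\beta\in(\gamma_*-1,\gamma_-)$. The gap condition enters through
\[
0<\kappa:=\gamma-\beta<2 .
\]
Let $\psi$ be given by Lemma~\ref{lem:sub} with $d=|\delta|$, and set $\psi_R=R^{-\beta}/\omega(R)$. Then $\psi\asymp\psi_\varrho$ and $|\nabla^j\psi|\le C\varrho^{-j}\psi$ for $j=1,2$. Moreover,
\begin{equation}\label{psi}
(\rho/R)^{\kappa}\le\psi_\rho/\psi_R\le C(\rho/R)^{\kappa/2}\qquad\text{for }1\le\rho\le R .
\end{equation}

Let $S=\partial F\times\R$. On the side of $\partial Z$ where $S$ lies we use the coordinates $(e^\lambda y,h)$, with $(y,h)\in S$ and $\lambda\in\R$. The volume element is $e^{n\lambda}|\delta(y)|\d\lambda\d\mathcal H^n$. Given $\theta\colon S\to\R$, we define
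\[
D_\theta=\{(e^\lambda y,h)\colon(y,h)\in S,\ \lambda>\theta(y,h)\}.
\]
When $\theta$ is constant, $D_\theta$ is a dilation of $F\times\R$ or of its complement, and has zero nonlocal mean curvature.

\begin{lemma}\label{lem:barrier}
Given $A\ge1$, there are positive constants $\eta_0$, $\epsilon_0$, $c$, $C$ with the following property. Let $R$ be large, let $(y_0,h_0)\in S\cap B_{AR}$, and let $\vartheta\colon S\to[-A,A]$ be continuous, with
\[
\vartheta=\frac{\psi(y)}{\psi_R}+c_1+c_2\frac hR+c_3\frac{h^2}{R^2}+c_4\frac{|y|^2}{R^2}\qquad\text{in }S\cap B_{R/A}(y_0,h_0)
\]
and $|c_i|\le A$. For $\epsilon\in(0,1]$, let $\theta=-\epsilon\vartheta$, let $X_0$ be the point of $\partial D_\theta$ over $(y_0,h_0)$, and write $r=\varrho(y_0)$.

Then:
\begin{enumerate}[label={\rm(\alph*)}]
\item If $r\le\eta_0R$, we have $H_{D_\theta}(X_0)\le-c\,\epsilon\,\omega(R)R^{-1-s}(R/r)^{\beta+1+s}$.
\item If $r\ge\eta_0R$ and $\epsilon\le\epsilon_0$, we have $|H_{D_\theta}(X_0)|\le C\epsilon\,\omega(R)R^{-1-s}$.
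\end{enumerate}
\end{lemma}

\begin{proof}
A dilation by a bounded factor reduces us to the case $\theta(y_0,h_0)=0$, with comparable constants. Then $X_0=(y_0,h_0)$. Subtracting $H_{D_0}(X_0)=0$ and writing $\Psi_t(y,h)=(e^{t\theta}y,h)$, we obtain
\begin{equation}\label{Hbar}
H_{D_\theta}(X_0)=2\int_0^1\PV\int_S\theta\,e^{nt\theta}|\delta|\,K(X_0-\Psi_t)\d\mathcal H^n\d t .
\end{equation}
We compare this with its linear part $2\PV\int_S\theta\,|\delta|\,K(X_0-\cdot)$. Note that, for $\rho\ge r$, the integral of $|\delta|$ over $S\cap B_\rho(X_0)$ is at most $C\rho^n\omega(\rho)$.

We begin with (a). Let
\[
\mathsf g=\epsilon\,\psi_R^{-1}r^{-\beta-1-s}=\epsilon\,\omega(R)R^{-1-s}(R/r)^{\beta+1+s}.
\]
If $\eta_0$ is small, then $|X_0-\Psi_t(X)|\asymp|X_0-X|$ on $S$. Hence the region outside $B_{R/A}(X_0)$ contributes to~\eqref{Hbar} at most
\begin{equation}\label{err1}
C\epsilon\,\omega(R)R^{-1-s}=C(r/R)^{\beta+1+s}\,\mathsf g .
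\end{equation}

Consider now the linear part inside $B_{R/A}(X_0)$. Integrating first in $h$ and using Lemma~\ref{lem:sub}, we see that the term $\psi/\psi_R$ contributes at most $-c\,\mathsf g$, up to another error of size~\eqref{err1}. The term linear in $h-h_0$ contributes zero, by symmetry. The terms $(h-h_0)^2$ and $|y|^2-|y_0|^2$ contribute at most
\begin{equation}\label{err2}
C\epsilon R^{-2}\sum_{\rho}\rho^{1-s}\omega(\rho)\le C\epsilon R^{-2}r^{1-s}\omega(r)\le C(r/R)^{2-\kappa}\,\mathsf g .
\end{equation}
Here the sum runs over dyadic $\rho\in[r,R]$, and we have used $\gamma>1$ and~\eqref{psi}.

It remains to bound the nonlinear error inside $B_{R/A}(X_0)$. Let $\mu(\rho)=\rho/R+\psi_\rho/\psi_R$. On an annulus $|X-X_0|\asymp\rho\ge r$ we have $|\theta|\le C\epsilon\mu(\rho)$. The integrand differs there from its linear part by at most $C\theta^2|\delta|\rho^{-n-1-s}$.

In the ball $B_r(X_0)$, the scale invariant $C^2$ norm of $\theta$ is at most $C\epsilon\mu(r)$, which is small. In local coordinates $z$ centered at $X_0$, the integrand is the sum of an odd homogeneous function of degree $-n-s$, whose principal value vanishes, and a term $O(|z|^{1-n-s})$. Both depend in a Lipschitz way on $t\theta\in C^2$. So this ball obeys the same bound as the annulus with $\rho=r$. Altogether, the nonlinear error is at most
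\begin{equation}\label{err3}
C\epsilon^2\sum_\rho\mu(\rho)^2\omega(\rho)\rho^{-1-s}\le C\big((r/R)^{2-\kappa}+(r/R)^{\kappa/2}\big)\,\mathsf g ,
\end{equation}
where we have used $\kappa<2<\beta+1$. For small $\eta_0$, the errors \eqref{err1}--\eqref{err3} are absorbed by $-c\,\mathsf g$. This proves (a).

In case (b), the scale invariant $C^2$ norm of $\theta$ near $X_0$, at scale $R$, is at most $C\epsilon$, and $|\theta|\le C\epsilon$ everywhere. The same estimates for~\eqref{Hbar} give the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:liouville}}

By Lemma~\ref{lem:cones} and~\ref{K2}, either $E$ is a horizontal half-space, and we are done, or its blow-downs converge to $Z$. We assume the latter. The convergence is then smooth away from the axis $\{x=0\}$.

It suffices to show that $E^+=\emptyset$. Indeed, reflecting in $h$, taking complements, and exchanging $m$ and $k$, this also gives $E^-=\R^n$.

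Suppose that $E^+\neq\emptyset$. Since $E^+\times\R\subset E$ and $Z\not\subset E$, Proposition~\ref{prop:leaf} shows that $F:=E^+$ is an inner leaf. We will use the inner field to confine $E\setminus Z$ to a thin neighborhood of the axis. We will then use an outer field to reach a contradiction.

\smallskip
\emph{Step 1: $E$ is asymptotic to $F\times\R$ in an average sense.} We claim that
\begin{equation}\label{mass}
\mathsf m(R):=R^{1+s}\int_{E\setminus(F\times\R)}(R+|X|)^{-n-1-s}\d X=o(\omega(R))\quad\text{as }R\to\infty .
\end{equation}
Let
\[
\vartheta(y,h)=\max\Big\{1+\frac{\psi(y)}{\psi_R}-\frac{|y|^2+(h-R)^2}{R^2},\,-1\Big\}.
\]
Since $\kappa<2$, the set $\{\vartheta\ge0\}$ lies in $B_{CR}$. At each of its points, $\vartheta$ satisfies the hypotheses of Lemma~\ref{lem:barrier}, with $A$ independent of $R$.

We have $D_0=F\times\R\subset E$. Let $\epsilon\in[0,1]$ be the largest number such that $D:=D_{-\epsilon\vartheta}\subset E$. At height $h=R$, we have $\vartheta\ge1/2$ for $|y|\le R/2$. Since $E_R\to F$, it follows that $\epsilon\to0$ as $R\to\infty$.

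By the maximality of $\epsilon$, there is a point $X_0\in\partial D\cap\partial E$ lying over $\{\vartheta\ge0\}$. Moreover $\epsilon>0$, since otherwise~\ref{K4} would give $E=F\times\R\subset Z$. Again by~\ref{K4},
\[
H_D(X_0)\ge2\int_{E\setminus D}K(X_0-Y)\d Y\ge0 .
\]
Hence we are in case (b) of Lemma~\ref{lem:barrier}, and the last integral is at most $C\epsilon\,\omega(R)R^{-1-s}$. On the other hand, $D\setminus(F\times\R)$ has measure at most $C\epsilon R^n\omega(R)$. Therefore $\mathsf m(R)\le C\epsilon\,\omega(R)$, and~\eqref{mass} follows.

\smallskip
\emph{Step 2: $E\setminus Z$ is thin.} Fix $\eta>0$ and a point of $\partial Z$ with $|X|=R$ large and $|x|\ge\eta R$. In a cylinder of size $c\eta R$ around this point, $\partial E$ and $\partial F\times\R$ are ordered graphs over a hyperplane. After rescaling the cylinder to unit size, these graphs are bounded in $C^3$.

Let $w\ge0$ be the difference of the two rescaled graphs. We subtract their equations. The part of $E\setminus(F\times\R)$ outside the cylinder contributes at most $C\mathsf m(R)/R$, and we get
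\[
\PV\int_{B_1}\frac{w(\zeta)-w(\bar\zeta)}{|\zeta-\bar\zeta|^{n+1+s}}\,\mathsf a(\zeta,\bar\zeta)\d\bar\zeta\le C\Big(w(\zeta)+\frac{\mathsf m(R)}R\Big)\quad\text{for }\zeta\in B_{1/2}\subset\R^n .
\]
The coefficient $\mathsf a$ is symmetric and lies between two positive constants. The local boundedness estimate for subsolutions of such equations~\cite{Cozzi} gives
\[
\sup_{B_{1/4}}w\le C\big(\|w\|_{L^1(B_1)}+\mathsf m(R)/R\big)\le C\,\mathsf m(R)/R,
\]
with $C$ depending on $\eta$.

In the original variables, $\partial E$ is thus at distance $o(\omega(R))$ from $\partial F\times\R$ in this region. By Proposition~\ref{prop:leaf}, $\partial F\times\R$ lies inside $Z$, at distance at least $c\,\omega(R)$ from $\partial Z$. Hence $E\subset Z$ in the region. As $\eta$ is arbitrary and the slices are monotone, we conclude that
\begin{equation}\label{thin}
\sup\{|x|\colon(x,h)\in E\setminus Z,\ h\ge-R\}=o(R).
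\end{equation}

\smallskip
\emph{Step 3: the contradiction.} By Lemma~\ref{lem:outer} there is an outer leaf. From now on $F$, $\omega$, $\psi$, and the coordinates $(y,\lambda,h)$ refer to this leaf. Let
\[
\tau(R)=\sup\{e^\lambda\colon(e^\lambda y,-R)\in E\}.
\]
This function is nondecreasing. It is positive for large $R$, because $E\not\subset Z$, and it is $o(R)$ by~\eqref{thin}. So there are arbitrarily large $R$ such that $\tau(R')/R'\le2\tau(R)/R$ for all $R'\ge R$.

For such an $R$ we dilate $E$ by $1/\tau(R)$, and keep the names $E$ and $R$ for the dilated objects. We still have $R\to\infty$. In addition, $\tau(R)=1$ and
\begin{equation}\label{slices}
E_{-R'}\setminus\C\subset\Big(\frac{2R'}R\,F\Big)\cap B_{o(1)R'}\qquad\text{for all }R'\ge R .
\end{equation}

For $t\in\R$ let
\[
\theta_t(y,h)=\min\Big\{t+\frac{h^2}{R^2}-\min\Big\{\frac{\psi(y)}{\psi_R},1\Big\},\,10\Big\}.
\]
Take the least $t$ for which $D:=D_{\theta_t}$ does not meet $E\cap\{|h|\le10R\}$. Since $\tau(R)=1$, we have $t\ge-1$. On $E\cap\{|h|\le10R\}$ we have $\lambda\le\log20<3$, so $t\le4$.

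The set $\overline E\cap\{\lambda\ge-2,\ |h|\le10R\}$ is compact. Hence $\partial D$ touches $\partial E$ at a point $X_0=(e^{\lambda_0}y_0,h_0)$, with $-2\le\lambda_0\le3$. It follows that $h_0^2\le5R^2$ and, by~\eqref{slices}, that $\varrho(y_0)=o(R)$.

Near $(y_0,h_0)$, on a scale comparable to $R$, neither of the two truncations in $\theta_t$ is active. Thus Lemma~\ref{lem:barrier}(a) applies with $\epsilon=1$ and $\vartheta=-\theta_t$. It gives
\begin{equation}\label{strict}
\frac{H_D(X_0)}{\omega(R)R^{-1-s}}\longrightarrow-\infty .
\end{equation}

On the other hand, $D\cap E\subset\{h<-10R\}$. By~\eqref{slices} and scaling, the slice of $D\cap E$ at height $h$ has measure at most
\[
(2|h|/R)^n\,|(F\setminus\C)\cap B_R|\le C|h|^nR^{-1}\omega(R).
\]
Applying~\ref{K4} to the minimizer $E^c$, we get
\[
H_D(X_0)\ge-2\int_{D\cap E}K(X_0-Y)\d Y\ge-\frac{C\omega(R)}R\int_R^\infty h^{-1-s}\d h=-C\omega(R)R^{-1-s}.
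\]
This contradicts~\eqref{strict}, and the proof is complete. \qed

\section{Construction of the graph}\label{sec:construction}

We now produce a set to which Theorem~\ref{thm:liouville} applies. We first solve an equation with a forcing term on the whole space, since this preserves admissibility. We call a function \emph{admissible} if its subgraph is admissible.

\begin{lemma}\label{lem:approx}
Let $g\colon\R^n\to[-1,1]$ be Lipschitz and admissible, and let $\mu>0$.

Then, there is an admissible Lipschitz function $u$, with $|\mu u|\le1$, whose subgraph minimizes
\[
P_s(E)-\int_E\big(g(x)-\mu h\big)\d x\d h
\]
with respect to compact perturbations.
\end{lemma}

\begin{proof}
For $\epsilon>0$ let $K^\epsilon(X)=(|X|^2+\epsilon^2)^{-(n+1+s)/2}$, and let $\Xi(d,t)=2\int_0^t(d^2+\tau^2+\epsilon^2)^{-(n+1+s)/2}\d\tau$. The curvature of the subgraph of $u$ for the kernel $K^\epsilon$ is
\[
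\mathcal H^\epsilon u(x)=\int_{\R^n}\Xi\big(|x-y|,u(x)-u(y)\big)\d y .
\]
For small $\eta>0$, the map $Tu=u-\eta(\mathcal H^\epsilon u+\mu u-g)$ preserves the order of bounded continuous functions. It also satisfies $T(u+c)=Tu+(1-\eta\mu)c$ for constants $c$. Hence it is a contraction. Its fixed point $u_\epsilon$ satisfies $|\mu u_\epsilon|\le1$ and, by translation invariance, $\operatorname{Lip}u_\epsilon\le\mu^{-1}\operatorname{Lip}g$.

We check that $T$ preserves admissibility. Invariance under $O(m)\times O(k)$ is clear. An invariant function $u$ is nondecreasing in $|x'|$ if and only if $u(x)\ge u(\bar x)$ for $x\in\Pi=\{x_1>t\}$ and all $t>0$, where $\bar x$ is the reflection of $x$ across $\partial\Pi$. Assume this, and let $x\in\Pi$ and $v=u(\bar x)$. The expression $Tu(x)$ does not increase if we replace the value $u(x)$ in it by $v$. Therefore
\[
Tu(x)-Tu(\bar x)\ge\eta\big(g(x)-g(\bar x)\big)+\eta\int_\Pi\big(\Xi_y(v-u(\bar y))-\Xi_y(v-u(y))\big)\d y,
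\]
where $\Xi_y=\Xi(|x-y|,\cdot)-\Xi(|x-\bar y|,\cdot)$. The function $\Xi_y$ is increasing, so the right-hand side is nonnegative. The variable $x''$ is treated in the same way. Thus $u_\epsilon$ is admissible.

Minimality follows from the calibration of~\cite{Cabre}, applied to the vertical translates of the subgraph $E$ of $u_\epsilon$. Let $\phi(x,h)=u_\epsilon(x)-h$, and let $E'$ be a compact perturbation of $E$. We have
\[
|\one_{E'}(X)-\one_{E'}(Y)|\ge\operatorname{sign}\big(\phi(X)-\phi(Y)\big)\big(\one_{E'}(X)-\one_{E'}(Y)\big),
\]
with equality for $E'=E$. Integrating against $K^\epsilon$, we find that the $K^\epsilon$-perimeter of $E'$ exceeds that of $E$ by at least
\[
\int(\one_{E'}-\one_E)\,\mathcal H^\epsilon u_\epsilon=\int(\one_{E'}-\one_E)(g-\mu u_\epsilon)\ge\int(\one_{E'}-\one_E)(g-\mu h).
\]
Finally, let $\epsilon\to0$. A subsequence of $u_\epsilon$ converges locally uniformly, with bounded Lipschitz constants, and minimality passes to the limit as in~\ref{K1}.
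\end{proof}

\begin{proposition}\label{prop:cross}
There exists $E\in\M_{n+1}$ which is not a half-space, does not contain $Z$, and is not contained in $Z$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:approx} with $\mu=1/j$ and $g_j=\tanh\big(j(b|x'|-a|x''|)\big)$. Let $u_j$ be the resulting function and $E_j$ the subgraph of $u_j-u_j(0)$. Along a subsequence, $u_j(0)/j\to t\in[-1,1]$, and $E_j$ converges to a minimizer $E_\infty$ of
\[
P_s(E)-\int_E(\one_Z-\one_{Z^c}-t).
\]

We claim that $E_\infty\supset Z$ if $t\le0$. Let $W=Z\setminus E_\infty$ and $W_r=W\cap B_r$, and write $L(A,B)=\iint_{A\times B}K$. Comparing $E_\infty$ with $E_\infty\cup W_r$, and the minimizer $Z$ with $Z\setminus W_r$, we get
\begin{align*}
|W_r|&\le L(W_r,E_\infty^c\setminus W_r)-L(W_r,E_\infty),\\
0&\le L(W_r,Z\setminus W_r)-L(W_r,Z^c).
\end{align*}
Adding the two inequalities gives $|W_r|\le2L(W_r,W\setminus W_r)$. We integrate this over the level sets of $\zeta(X)=(1+|X|/R)^{-n-2}$ and obtain
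\[
\int_W\zeta\le2\iint_{W\times W}\big(\zeta(X)-\zeta(Y)\big)_+K(X-Y)\le CR^{-s}\int_W\zeta .
\]
For $R$ large this forces $|W|=0$, as claimed. In the same way, $E_\infty\subset Z$ if $t\ge0$.

For a set $E\subset\R^{n+1}$ define
\[
\mathsf d(E,r)=\frac{|(E\triangle\{h<0\})\cap B_r|}{|B_r|}.
\]
There is $d_0>0$ such that $\mathsf d(E,r)\ge2d_0$ for all $r$ whenever $E\supset Z$ or $E\subset Z$. Hence $\liminf_j\mathsf d(E_j,r)\ge2d_0$ for each $r>0$.

For fixed $j$, every blow-up of $E_j$ at the origin is a Lipschitz subgraph in $\M_{n+1}$, with the origin on its boundary. Its blow-downs cannot be $Z$, so it equals $\{h<0\}$, by Lemma~\ref{lem:cones} and~\ref{K2}. Thus $\mathsf d(E_j,r)\to0$ as $r\to0$.

For large $j$ there is therefore a smallest $r_j>0$ with $\mathsf d(E_j,r_j)=d_0$, and $r_j\to0$. The sets $E_j/r_j$ minimize functionals whose forcing terms are $O(r_j^s)$ on compact sets. A subsequence converges to some $E\in\M_{n+1}$ with
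\[
\mathsf d(E,1)=d_0,\qquad \mathsf d(E,r)\le d_0\quad\text{for }r\le1 .
\]
The first property excludes $E\supset Z$, $E\subset Z$, and $E=\{h<0\}$. The second one excludes the other horizontal half-spaces, which are the only admissible ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $E$ be given by Proposition~\ref{prop:cross}. By Theorem~\ref{thm:liouville}, it is the subgraph of a smooth admissible function on $\R^n$, and this function is not affine. Its nonlocal mean curvature vanishes by~\ref{K4}. Its blow-downs converge to $Z$ by Lemma~\ref{lem:cones} and~\ref{K2}. This proves (b).

Lemma~\ref{lem:outer} gives an outer leaf $F_+$. Applied to the reflected complement of $E$, it gives an inner leaf $F_-$. Now (a) follows from Proposition~\ref{prop:leaf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $s$, the cone of Theorem~\ref{thm:pal} is a minimizer and satisfies~\eqref{gap}, by Proposition~\ref{prop:gap}. We conclude by Theorem~\ref{thm:general}(b).
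\end{proof}

\begin{remark}
The minimality of $\C$ is also necessary in Theorem~\ref{thm:general}(b). By Lemma~\ref{lem:cones}, whose proof does not use it, the blow-down of a non-affine admissible entire $s$-minimal graph is $Z$. Hence $Z$ and $\C$ are minimizers.
\end{remark}

\appendix

\section{The gap condition in dimension seven}\label{sec:gap}

Here we prove Proposition~\ref{prop:gap}. Let $n=7$. Exchanging the two factors if necessary, we may assume that $k\in\{1,2,3\}$. The proof compares the moments of $\xi$ on $M$ with those on an equator of $S^6$.

\smallskip
\emph{Step 1: reduction to $s=0$.} Let $V(b)$ be the fraction of $S^6$ on which $|x''|<b$. As $s\to0$, the quantity $sH_\C(e)$ for the cone of aperture $b$ tends to $|S^6|(1-2V(b))$, locally uniformly in $b\in(0,1)$. Since the aperture of the Lawson cone is unique, it converges to the solution of $V(b)=1/2$.

The integrand in~\eqref{Lambda} is $O(|e-y|^{-4-s})$ and $M$ has dimension $5$. So the right-hand side of~\eqref{Lambda} is continuous in $(s,b,\gamma)$ up to $s=0$. It is therefore enough to prove that
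\begin{equation}\label{goal}
\langle\K_{3/2}-\xi\,\K_0\rangle>0\qquad\text{when }s=0\text{ and }V(b)=\tfrac12 .
\end{equation}

\smallskip
\emph{Step 2: the mean curvature of $M$.} The classical mean curvature of $M$ in $S^6$ is a constant $\mathsf h$, with $|\mathsf h|=|5b^2-(k-1)|/(ab)$. We claim that $|\mathsf h|\le3/2$.
\begin{itemize}[leftmargin=*]
\item If $k=1$, then $V=\frac{15}8(b-\frac23b^3+\frac15b^5)$ and $V(2/7)>0.507$. Hence $b<2/7$ and $|\mathsf h|<10/\sqrt{45}<3/2$.
\item If $k=2$, then $V=1-(1-b^2)^{5/2}$. Hence $1/5<b^2<1/4$ and $|\mathsf h|<5/8$.
\item If $k=3$, then $V=\frac52b^3-\frac32b^5$. Hence $2/5<b^2<1/2$ and $|\mathsf h|<1.03$.
\end{itemize}

\smallskip
\emph{Step 3: the moments.} Let $\zeta=e\cdot\nu(y)$. On $M$ we have $|\nabla\xi|^2=1-\xi^2-\zeta^2$ and $\Delta\xi=-5\xi\pm\mathsf h\zeta$. From $\langle\Delta\xi^{2i+2}\rangle=0$ we get
\begin{align*}
(2i+1)\langle\xi^{2i}\rangle&=(2i+6)\langle\xi^{2i+2}\rangle+\big\langle\xi^{2i}\big((2i+1)\zeta^2\mp\mathsf h\,\xi\zeta\big)\big\rangle\\
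&\ge\Big(2i+6-\frac{\mathsf h^2}{4(2i+1)}\Big)\langle\xi^{2i+2}\rangle .
\end{align*}
This is a form of the monotonicity formula. Write $\langle\xi^{2i}\rangle=U_i\,(1/2)_i/(3)_i$, where $(\cdot)_i$ is the rising factorial. Then $U_0=1$ and
\[
U_{i+1}\le\frac{U_i}{1-x_i},\qquad x_i=\frac9{16(2i+1)(2i+6)} .
\]
We have $x_0=3/32$ and
\[
\sum_{i\ge1}x_i=\frac9{16}\Big(\frac{\log2+3/4}5-\frac16\Big)<0.069 .
\]
Thus $\prod_i(1-x_i)\ge\frac{29}{32}\cdot0.931>0.843$, and
\begin{equation}\label{Ui}
U_i<1.19\qquad\text{for all }i .
\end{equation}
The odd moments vanish, since $M=-M$.

\smallskip
\emph{Step 4: the series.} Expanding in powers of $\xi$ and using the Beta integral, for $n=7$ and $s=0$ we find
\[
2\Gamma(\tfrac72)\,\K_\gamma(\xi)=\sum_{j\ge0}\frac{(2\xi)^j}{j!}\,\Gamma\Big(\frac{6-\gamma+j}2\Big)\Gamma\Big(\frac{1+\gamma+j}2\Big).
\]
In particular $\xi\,\K_0(\xi)=\K_1(\xi)-\K_1(0)$. Set
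\[
A_i=\Gamma(i+\tfrac94)\Gamma(i+\tfrac54),\qquad B_i=\Gamma(i+\tfrac52)\Gamma(i+1).
\]
By the log-convexity of $\Gamma$, we have $B_i\ge A_i$. Since $4^i(1/2)_i/(2i)!=1/i!$, it follows from~\eqref{Ui} that
\[
2\Gamma(\tfrac72)\,\langle\K_{3/2}-\xi\,\K_0\rangle=A_0-\sum_{i\ge1}\frac{B_i-A_i}{i!\,(3)_i}\,U_i\ge A_0-1.19\,\mathsf S,
\]
where $\mathsf S=\sum_{i\ge1}(B_i-A_i)/(i!\,(3)_i)$.

To compute $\mathsf S$ we use Gauss's formula
\[
\sum_{i\ge0}\frac{\Gamma(i+p)\Gamma(i+q)}{i!\,\Gamma(i+c)}=\frac{\Gamma(p)\Gamma(q)\Gamma(c-p-q)}{\Gamma(c-p)\Gamma(c-q)},\qquad c>p+q .
\]
Both $A_i$ and $B_i$ correspond to $p+q=7/2$. Since $B_i/A_i=1+O(1/i)$, the difference of the two series is holomorphic in $\operatorname{Re}c>5/2$. We may thus evaluate the difference of the two formulas at $c=3$. This gives
\[
\mathsf S=4\sqrt\pi\,\Big(\frac53\,\frac{\Gamma(5/4)^2}{\Gamma(3/4)^2}-\frac34\Big)-B_0+A_0 .
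\]
With $\Gamma(5/4)=0.906402\ldots$ and $\Gamma(3/4)=1.225416\ldots$, we obtain $A_0=1.0269\ldots$, $B_0=1.3293\ldots$, and $\mathsf S<0.846$. Therefore
\[
A_0-1.19\,\mathsf S>1.026-1.007>0,
\]
which proves~\eqref{goal}. \qed

\end{document}
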